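\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\q}{\mathsf q}
\newcommand{\tf}{\mathfrak f}
\newcommand{\tF}{\mathtt F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\ind}{\mathbf 1}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Ruelle cascades for directed polymers]{Continuous replica symmetry breaking for the high-dimensional directed polymer}
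\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the directed polymer in $\R^d$ with Gaussian steps, a finite-range Gaussian environment and periodic boundary conditions. We identify the joint law of the meeting times of any number of replicas as $d\to\infty$. On all large scales they are ultrametric and follow a Ruelle probability cascade. This holds uniformly in the length, the temperature and the covariance, with no perturbation of the Hamiltonian. For lengths $e^{o(d)}$ the cascade has one level, as on a tree. In the localized phase, if the length tends to infinity first, it has a continuum of levels and is described by the Bolthausen--Sznitman coalescent. The proof rests on the log-concavity of the environment seen from the polymer.
\end{abstract}

\maketitle

\section{Introduction and main results}

A directed polymer \cite{HH85,Com17} is a random walk reweighted by a random space-time potential. At low temperature it localizes: two independent samples in the same environment, called replicas, stay together a positive fraction of the time. The free energy determines the mean of this fraction. Berger and Nakajima \cite{BN26} recently completed the determination of the order of the free energy at high temperature in dimension two, and Junk and Lacoin \cite{JL26} have obtained near-critical bounds for $d\ge3$.

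The mean overlap does not say how the mass of the polymer measure is shared between competing corridors, or how these corridors are related. We answer both questions in high dimension. The answer differs from the one given by the usual mean-field theory.

\subsection{The model}

Let $(\omega_t)_{t\ge1}$ be i.i.d.\ centered Gaussian fields on $\R^d$, with continuous sample paths and covariance $R(x-y)$. We assume that, for some $\varrho\in(0,\sqrt d\,]$,
\begin{equation}\label{hyp}
R\text{ is radial},\qquad R\ge0,\qquad R(0)=1,\qquad R(x)=0\ \text{ for }|x|\ge\varrho .
\end{equation}
Thus the range is at most the typical length of a standard Gaussian step. For $\beta\ge0$ set $V_t=\beta\omega_t-\beta^2/2$.

Identify $\{1,\dots,N\}$ with $\T=\Z/N\Z$, and let $\Omega=(\R^d)^{\T}$. The polymer measure on $\Omega$ is
\[
\mu(d\eta)=\frac1Z\,e^{H(\eta)}d\eta,\qquad H(\eta)=\sum_{t\in\T}V_t(\eta_t)-\frac12\q(\eta,\eta),\qquad
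\q(\eta,\eta)=\sum_{t\in\T}|\eta_{t+1}-\eta_t|^2+\frac{|\bar\eta|^2}N .
\]
Here $\bar\eta=\frac1N\sum_t\eta_t$, and $d\eta$ is $(2\pi)^{-dN/2}$ times Lebesgue measure. The last term of $\q$ confines the center of mass and makes $\E Z=1$.

Given $V$, let $\gamma=\gamma^1,\gamma^2,\dots$ be i.i.d.\ with law $\mu$. We write $\Q$ for the joint law of all the variables and $\E$ for its expectation. Two paths are \emph{in contact} at time $t$ if their positions are at distance less than $\varrho$. The meeting time $T_{ij}$ is the first $t\in\{0,\dots,N-1\}$ at which $\gamma^i$ and $\gamma^j$ are in contact, and $T_{ij}=N$ if there is none. Our order parameter is
\[
\Pi(k)=\Pi_N(k):=\Q(T_{12}\ge k),\qquad 0\le k\le N .
\]

\subsection{Localization and the mean-field picture}

Let $(S_t)$ be a walk with standard Gaussian steps started at $0$, and let $\hat Z_n=\mathbf E[\exp\sum_{t=1}^nV_t(S_t)]$. The free energy and the Lyapunov exponents are
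\[
\tf(\beta)=\lim_{n\to\infty}\frac1n\E\log\hat Z_n,\qquad
\tF_p(\beta)=\lim_{n\to\infty}\frac1n\log\E\hat Z_n^p=\sup_n\frac1n\log\E\hat Z_n^p\quad(0<p\le1).
\]
Both exist by super-additivity, as in \cite[Ch.~2]{Com17} and \cite[\S4]{BN26}. There is a $\beta_c$ such that $\tf(\beta)<0$ exactly when $\beta>\beta_c$. For $d\ge3$, the classical second moment and fractional moment bounds give $0<\beta_c<\infty$. The following is known about the localized phase in closely related models.

\begin{theoremA}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item In every dimension, for $\beta>\beta_c$, the endpoint distribution has macroscopic atoms \cite{CH02,CSY03}. In the Ces\`aro sense they carry all the mass, both on the lattice \cite{BC20} and in continuous space \cite{BaS20}.
\item For two solvable models with $d=1$, the profile around the favorite point has an explicit limit \cite{CN16,DZ22}.
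\item On a tree, at low temperature, the overlap of two replicas is asymptotically $0$ or $1$, and the clusters have Poisson--Dirichlet masses \cite{DS88,Jag16}.
\end{enumerate}
\end{theoremA}

The structure in (iii) is called one-step replica symmetry breaking. It is also what the physics literature finds for short-range disorder when $d=\infty$, see \cite{CD90,MP91,BMP95}. Ben Arous and Kivimae \cite{BK24} have made the M\'ezard--Parisi theory rigorous in the limit $d\to\infty$ at fixed system size. For fixed $d$ and $N\to\infty$, the droplet theory \cite{FH91} predicts instead a single dominant corridor, with rare excitations of every size. We know of no description of the localized measure, for any $d\ge2$, that identifies the masses and remains valid as $N\to\infty$.

\subsection{Main results}

Let $1\ge x_1\ge\dots\ge x_m\ge0$. The \emph{Ruelle law} with these parameters is the law of the random partitions $\pi_1,\dots,\pi_m$ of $\mathbb N$, each refining the next, that are built by the following rule:
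\begin{equation}\label{rule}
\text{given their restrictions to }\{1,\dots,n\},\quad n+1\text{ joins a block $B$ of $\pi_l$ with probability }\frac{|B|-x_l}n .
\end{equation}
These are the partitions obtained by sampling from a Ruelle probability cascade \cite{Rue87}, and \eqref{rule} expresses the Ghirlanda--Guerra identities, see \cite{GG98} and \cite[Ch.~2]{Pan13}. For $0<x_l<1$ the block frequencies of $\pi_l$ are Poisson--Dirichlet with parameters $(x_l,0)$. Jointly, the $\pi_l$ are distributed as the Bolthausen--Sznitman coalescent at the times $-\log x_l$, see \cite{BS98}.

\begin{theorem}\label{thm:main}
For all $n,m\ge1$ and $\varepsilon>0$ there is $K=K(n,m,\varepsilon)$ with the following property. Let $d\ge K$, let $\beta\ge0$, let $R$ satisfy \eqref{hyp}, and let $K\le k_1\le\dots\le k_m\le N$. Then the joint law of the $m$ relations
\[
\{(i,j):\ i,j\le n,\ T_{ij}<k_l\},\qquad l=1,\dots,m,
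\]
is within total variation distance $\varepsilon$ of the Ruelle law with parameters $\Pi(k_1),\dots,\Pi(k_m)$, restricted to $\{1,\dots,n\}$. If also $k_m\le N/K$, the same holds with $|\gamma^i_0-\gamma^j_0|\le\sqrt{dk_l}$ in place of $T_{ij}<k_l$.
\end{theorem}

In particular, on every large scale the quenched law of the position of the polymer splits into clusters, and these are nested. Their masses do not self-average. For instance, taking $n=4$ gives
\[
\operatorname{Var}\big(\mu^{\otimes2}(T_{12}<k)\big)=\tfrac13\,\Pi(k)\big(1-\Pi(k)\big)+o(1)\qquad\text{as }d,k\to\infty .
\]
The next result says that the order parameter has no jumps. It can only change on scales that are exponential in $d$.

\begin{theorem}\label{thm:slow}
There is a universal constant $C$ such that, for all $d,\beta,R$ and $1\le k\le k'\le N$,
\[
0\le\Pi(k)^2-\Pi(k')^2\le C\,\frac{\log(k'/k)}d+\frac C{\min(d,k)^2}.
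\]
\end{theorem}

If $\log N=o(d)$, all the parameters in Theorem~\ref{thm:main} are therefore asymptotically equal. This proves the one-step picture for every subexponential length.

\subsection{Long polymers and the Bolthausen--Sznitman coalescent}

For longer polymers, the order parameter does change.

\begin{theorem}\label{thm:long}
Fix $d\ge3$ and $R$, and let $\beta>\beta_c$.
\begin{enumerate}[label=(\roman*)]
\item We have $\lim_{N\to\infty}\Pi_N(N)=0$.
\item For every $k$, we have $\liminf_{N\to\infty}\Pi_N(k)\ge1-C(d,R)\,k\,(\beta-\beta_c)$.
\end{enumerate}
\end{theorem}

Let $\tau_{ij}$ be the time at which $i$ and $j$ merge in the Bolthausen--Sznitman coalescent. Each $e^{-\tau_{ij}}$ is uniform on $[0,1]$.

\begin{corollary}\label{cor}
For each $d$ choose a covariance satisfying \eqref{hyp} and a value $\beta_d>\beta_c$. Let $N_d\to\infty$ fast enough. If $k_d\to\infty$ and $\Pi(k_d)\to x$, then as $d\to\infty$
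\[
\big(\Pi(T_{ij})\wedge x\big)_{i<j}\ \longrightarrow\ \big(e^{-\tau_{ij}}\wedge x\big)_{i<j}\qquad\text{in law}.
\]
If $\beta_d$ is close enough to $\beta_c$, one can take $x=1$.
\end{corollary}

\begin{remark}
The limits $d\to\infty$ and $N\to\infty$ thus do not commute, and the symmetry breaking is continuous when $N\to\infty$ first. This is compatible with the droplet theory. We observe the polymer near a given time, and by Theorem~\ref{thm:long}(i) two replicas do eventually meet with high probability. We make no claim about the overlap averaged over the whole length.
\end{remark}

Our proofs use Gaussian steps and periodic boundary conditions. They do not apply to the lattice model of \cite{BN26}, and they do not address the two-dimensional conjectures made there. We close with two conjectures suggested by our results.

\begin{description}
\item[Conjecture 1] Theorem~\ref{thm:main} also holds for the free endpoint of the polymer, and on $\Z^d$.
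\item[Conjecture 2] There is a universal $c>0$ such that, in the setting of Corollary~\ref{cor} with $x<1$, we have $\Pi(\lfloor k_de^{sd}\rfloor)\to xe^{-cs}$ for all $s>0$. This would agree with the $1/d$ decay of the KPZ exponents predicted in \cite{CGMMP98}.
\end{description}

\subsection{Organization of the paper and ideas of the proof}

Theorems~\ref{thm:main} and~\ref{thm:slow} are proved in Section~\ref{sec:proof}, using two lemmas whose proofs are in Section~\ref{sec:lemmas}. Section~\ref{sec:long} treats long polymers. There are four steps.

\begin{enumerate}[label=(\roman*)]
\item The joint law of a replica and of the environment seen from it is log-concave. So if a second replica makes a given type of excursion with probability $p$, such an excursion is nearly always available at an energy cost $O(1/p)$. By positive association, it remains available after the environment during the excursion is resampled.
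\item Suppose that $\Pi$ drops quickly near some scale. Then cheap excursions start and end close to time $0$, and $\gamma_0$ remains a good position after resampling either the past or the future. In high dimension, two independent resamplings have no good position in common. This gives Theorem~\ref{thm:slow}.
\item At any one scale, two replicas are therefore either together or entirely apart. Their displacements at that scale are then nearly equal or nearly orthogonal.
\item Shear invariance \cite{SVBO88,Mej04} gives an exact identity for these displacements. By (iii) and a thin-shell estimate, it reduces to \eqref{rule}.
\end{enumerate}
Theorem~\ref{thm:long}(i) follows from the strict inequality $\tF_p>p\tf$ for all $p\in(0,1]$. To prove it we combine the fractional moment bound of \cite{CV06} with a count of rare favorable regions. The count is borrowed from the argument behind the exponent $1+2/d$ in weak disorder \cite{Jun22}.

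\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:slow}}\label{sec:proof}

In this section and the next, $C,c,C_i,c_i$ are universal positive constants.

\subsection{Notation and basic estimates}

Write $F=\log Z$ and $Z(A)=Z\mu(A)$. Let $V'$ be a copy of $V$, independent of everything else. For an arc $S\subset\T$, let $V^S$ equal $V'$ at times in $S$ and $V$ at all other times. We write $Z^S,\mu^S,F^S$ for the corresponding objects. The replicas are always sampled from $\mu$.

The model is invariant under rotations of $\T$. So $\Pi(k)$ is the probability of no contact in any given arc of $k$ sites, and
\begin{equation}\label{convex}
\Pi(k)-\Pi(k+1)=\Q(\text{contact at $0$, none in }[1,k])\quad\text{is non-increasing in }k .
\end{equation}

\begin{lemma}\label{lem:resample}
The law of $\gamma$ under $\Q$ is log-concave. Moreover, let $\cC\subset\Omega^2$ be a Borel set of pairs with no contact in an arc $S$. Set $\cC_\gamma=\{\eta:(\gamma,\eta)\in\cC\}$ and $p=\Q((\gamma^1,\gamma^2)\in\cC)$. For all $w\ge0$:
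\begin{enumerate}[label=(\roman*)]
\item $\Q(F^S-F\ge w)=\Q(F-F^S\ge w)\le2e^{-w\Pi(|S|)}$;
\item $p\le4e^{-w\Pi(|S|)}+2e^w\,\E\mu^S(\cC_\gamma)$;
\item if $\cC$ depends only on the difference of the two paths, then $\Q(\mu^S(\cC_\gamma)\le e^{-2w})\le4e^{-wp}$.
\end{enumerate}
\end{lemma}

For an arc $S$ of $k$ sites, let $\sigma(k)=\|F-\E[F\mid V_{S^c}]\|_{L^4}$, where $V_{S^c}=(V_t)_{t\notin S}$. By (i), $\sigma(k)\le4/\Pi(k)$. Cutting an arc of $k'$ sites into arcs of at most $k$ sites and applying Burkholder's inequality gives
\begin{equation}\label{sigma}
\sigma(k')\le\frac{C\sqrt{1+k'/k}}{\Pi(k)},\qquad1\le k,k'\le N .
\end{equation}

For $b:\T\to\R$, define $X_b:\Omega\to\R^d$ and $\|b\|$ by $z\cdot X_b(\eta)=\q(bz,\eta)$ and $\|b\|^2|z|^2=\q(bz,bz)$ for $z\in\R^d$. By the Cauchy--Schwarz inequality, $\eta_t-\eta_0=X_b(\eta)$ for some $b$ with $\|b\|^2\le t$. The sheared environment $(\theta_{bz}V)_t(x)=V_t(x-b_tz)$ has the law of $V$, and a change of variables gives
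\begin{equation}\label{shear}
Z_{\theta_{bz}V}(A+bz)=e^{-\|b\|^2|z|^2/2}\,Z\,\mu\big(e^{-z\cdot X_b}\ind_A\big).
\end{equation}
If $b$ vanishes outside an arc $S$, the shear also preserves the conditional law given $V_{S^c}$. Hence
\begin{equation}\label{shearF}
\|F(\theta_{bz}V)-F(V)\|_{L^4}\le2\sigma(|S|).
\end{equation}

We need to control paths whose $\mu$-probability is as small as $e^{-w}$. For $w\ge4$ and a function $U$ on $\Omega$, we use the norm
\[
\nn U_w=\big(\E\,\|U\|_{L^w(\mu)}^4\big)^{1/4}.
\]
Let also $\osc_k(\eta)=\max_{0\le t\le k}|\eta_t-\eta_0|$.

\begin{lemma}\label{lem:reg}
Let $w\ge4$.
\begin{enumerate}[label=(\roman*)]
\item Let $b$ vanish outside an arc $S$. Let $e$ be a unit vector, possibly random, such that $(e,V_{S^c})$ is independent of $V_S$. Then $\nn{e\cdot X_b}_w\le C\|b\|\sqrt{w+\sigma(|S|)}$.
\item For $0\le k\le N$, we have $\nn{\osc_k}_w\le C\sqrt{dk\,(w+1/\Pi(k))}$.
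\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:resample} and~\ref{lem:reg} are proved in Section~\ref{sec:lemmas}. Our last tool is an exact identity.

\begin{lemma}\label{lem:ward}
Let $f$ be a bounded function of $(\gamma^i-\gamma^1)_{i\le n}$, and let $X^i=X_b(\gamma^i)$. Then
\[
\E\Big[f\,X^1\cdot\Big(\sum_{i=1}^nX^i-nX^{n+1}\Big)\Big]=d\,\|b\|^2\,\E f .
\]
In particular, $\E|X^1-X^2|^2=2d\|b\|^2$.
\end{lemma}

\begin{proof}
Fix a coordinate $a$. Let $\langle\cdot\rangle_s$ be the average over replicas drawn from $\mu$ tilted by $e^{s(X_b)_a}$, and let $U_s=X^1_a-s\|b\|^2$. By \eqref{shear}, the tilted measure is a translate of the polymer measure in a sheared environment. So the joint law of $U_s$ and the differences of the replicas, under $\E\langle\cdot\rangle_s$, does not depend on $s$. Now
\[
\frac d{ds}\langle fU_s\rangle_s=\Big\langle fU_s\Big(\sum_{i\le n}X_a^i-nX_a^{n+1}\Big)\Big\rangle_s-\|b\|^2\langle f\rangle_s .
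\]
All terms are integrable by Lemma~\ref{lem:reg}. Integrate over $s\in[0,1]$, take expectations, and sum over $a$.
\end{proof}

\subsection{Continuity of the order parameter}

We first show that independent resamplings have no good position in common. Given a radius $r$ and a set $\cG$ of times, define
\[
\cS_W(V)=\Big\{x\in\R^d:\ \max_{t\in\cG}\mu_V(|\eta_t-x|\le r)\ge e^{-W}\Big\}.
\]

\begin{lemma}\label{lem:sep}
There is $c_1>0$ such that the following holds. Let $1\le T\le N/2$ and $r=c_1\sqrt{dT}$, and let $\cG\subset[-T/2,T/2]$ have at most $d^3$ elements. Let $V^+,V^-$ be two environments with the law of $V$, with the pairs $(V^+_t,V^-_t)$ independent over $t$. Assume that $V_t^+$ and $V_t^-$ are independent for $t\in[1-T,T]$ and equal otherwise. Then
\[
\Q\big(\cS_d(V^+)\cap\cS_d(V^-)\ne\emptyset\big)\le\frac C{d\,\Pi(T)} .
\]
\end{lemma}

\begin{proof}
Call this probability $p$. Let $b_t=\min(1,2-2|t|/T)$ on $[1-T,T]$ and $b_t=0$ elsewhere. Then $b=1$ on $\cG$ and $\|b\|^2\le5/T$. Fix $z$ with $|z|\le\rho:=\sqrt{2dT/5}$. By \eqref{shear} and $e^y+e^{-y}\ge2$,
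\[
\sum_\pm Z_{\theta_{\pm bz}V^+}(A\pm bz)\ge2e^{-d}Z_{V^+}(A)\qquad\text{for every }A .
\]
By \eqref{shearF}, outside an event of probability $4\sigma(2T)/d$, both sheared partition functions are at most $e^dZ_{V^+}$. In that case, $x\in\cS_d(V^+)$ implies $x\pm z\in\cS_{3d}(\theta_{\pm bz}V^+)$ for at least one sign. The pairs $(\theta_{\pm bz}V^+,V^-)$ have the same law as $(V^+,V^-)$. So the difference set $\mathcal D=\cS_{3d}(V^+)-\cS_{3d}(V^-)$ satisfies
\[
\Q(z\in\mathcal D)+\Q(-z\in\mathcal D)\ge p-4\sigma(2T)/d .
\]
A probability measure gives mass $e^{-3d}$ or more to at most $e^{3d}$ disjoint balls. Hence $\cS_{3d}$ is covered by $d^3e^{3d}$ balls of radius $2r$, and $\mathcal D$ is covered by $d^6e^{6d}$ balls of radius $4r$. Averaging over $|z|\le\rho$ gives
\[
p-4\sigma(2T)/d\le2d^6e^{6d}(4r/\rho)^d\le2e^{-d}
\]
if $c_1$ is small enough. We conclude by \eqref{sigma}.
\end{proof}

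\begin{proposition}\label{prop:slow}
There is $C_2$ such that, if $1\le k\le N/2$ and $\Pi(k)\ge C_2/\min(d,k)$, then
\[
\Pi(k)-\Pi(k+1)\le\frac C{d\,k\,\Pi(k)} .
\]
\end{proposition}

\begin{proof}
We choose a small constant $c_2$ and then a large constant $C_2$. Note that the hypothesis forces $d,k\ge C_2$. Set
\[
u=\lfloor c_2k\Pi(k)\rfloor\ge1,\qquad T=k-u,\qquad r=c_1\sqrt{dT},\qquad p=\Pi(T)-\Pi(k).
\]
By \eqref{convex}, $p\ge u(\Pi(k)-\Pi(k+1))$. So it suffices to prove $p\le12/d$.

\smallskip\noindent\emph{Step 1: two crossing excursions.}
Let $S_+=[1,T]$ and $S_-=[1-T,0]$. Let $\cC^+$ be the set of pairs with no contact in $S_+$ and some contact in $[1-u,0]$. Let $\cC^-$ be the set of pairs with no contact in $S_-$ and some contact in $[1,u]$. Both sets have probability $p$. The environments $V^\pm=V^{S_\pm}$ satisfy the assumption of Lemma~\ref{lem:sep}. Write $\mu^\pm$ for their polymer measures. By Lemma~\ref{lem:resample}(iii), outside an event of probability $8e^{-pd/4}$,
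\begin{equation}\label{step1}
\mu^+(\cC^+_\gamma)\ge e^{-d/2}\qquad\text{and}\qquad\mu^-(\cC^-_\gamma)\ge e^{-d/2}.
\end{equation}

\noindent\emph{Step 2: locating the contacts.}
By Lemma~\ref{lem:reg}(ii), $\E\max_{|t|\le u}|\gamma_t-\gamma_0|\le C\sqrt{du/\Pi(k)}\le C\sqrt{c_2}\,r$. Let $u'=\lceil u/d^2\rceil$ and $\cG=(-u+u'\Z)\cap[-u,u]$, so that $|\cG|\le2d^2+1$. Define
\[
M(\eta)=\max_{t\in\cG}\ \max_{0\le s<u'}|\eta_{t+s}-\eta_t| .
\]
For $w\ge4$ we have $\|\max_j|U_j|\|_{L^w}^4\le\sum_j\|U_j\|_{L^w}^4$, and therefore
\begin{equation}\label{max}
\nn{\max_{j\le J}|U_j|}_w\le J^{1/4}\max_{j\le J}\nn{U_j}_w .
\end{equation}
Since $u'-1\le u/d^2$ and $1/\Pi(k)\le d$, Lemma~\ref{lem:reg}(ii) gives $\nn M_d\le C\sqrt{du}\le C\sqrt{c_2}\,r$. Take $c_2$ small. Then, outside an event of probability $1/4$, we have both $\max_{|t|\le u}|\gamma_t-\gamma_0|\le r/3$ and $\|M\|_{L^d(\mu^\pm)}\le r/(3e)$. The latter bound implies $\mu^\pm(M>r/3)\le e^{-d}$.

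\smallskip\noindent\emph{Step 3: a common good position.}
Assume \eqref{step1} and the bounds of Step 2. For $C_2$ large we have $\varrho\le r/3$. So a path $\eta\in\cC_\gamma^\pm$ with $M(\eta)\le r/3$ satisfies $|\eta_t-\gamma_0|\le r$ for some $t\in\cG$. Such paths have $\mu^\pm$-mass at least $e^{-d/2}-e^{-d}\ge|\cG|e^{-d}$. Hence $\gamma_0\in\cS_d(V^+)\cap\cS_d(V^-)$. By Lemma~\ref{lem:sep}, this has probability at most $C/C_2\le1/4$. It follows that $8e^{-pd/4}\ge1/2$, so $p\le12/d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Suppose that $j<N$ and $\Pi(j)\ge3C_2/\min(d,j)$. Apply Proposition~\ref{prop:slow} at $j'=\lfloor j/2\rfloor$. By \eqref{convex},
\[
\Pi(j)^2-\Pi(j+1)^2\le2\Pi(j')\big(\Pi(j')-\Pi(j'+1)\big)\le\frac C{dj}.
\]
Sum this from $j=k$ until either $k'$ is reached or the condition on $\Pi(j)$ fails. In the second case, the remaining decrease of $\Pi^2$ is at most $(3C_2/\min(d,k))^2$.
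\end{proof}

\subsection{The overlap at a given scale}

Consider any sequence of models and scales such that
\begin{equation}\label{seq}
d\to\infty,\qquad k\to\infty,\qquad4k\le N,\qquad\Pi(k)\to x .
\end{equation}
Let $u=\lceil k/\min(d,\sqrt k)\rceil$. Then $u/k\to0$, and Theorem~\ref{thm:slow} gives
\begin{equation}\label{plateau}
\Pi(u)\to x,\qquad\Pi(4k)\to x .
\end{equation}
We measure the displacement at scale $k$ by
\[
X(\eta)=\frac{\eta_{3k}-3\eta_{2k}+3\eta_k-\eta_0}{\sqrt{6k}} .
\]
Then $X=X_b$, where $b$ is the piecewise linear function with values $\sqrt{k/6}\,(0,1,-1,0)$ at $0,k,2k,3k$ that vanishes outside $[0,3k]$. It has mean zero and $\|b\|=1$. Set
\[
X^i=X(\gamma^i),\qquad v=\frac1d\,\E|X^1|^2,\qquad O_{ij}=\frac{X^i\cdot X^j}{dv}.
\]

\begin{proposition}\label{prop:overlap}
Assume \eqref{seq} with $x>0$. Then $O_{11}\to1$ and $O_{12}-\ind_{\{T_{12}<k\}}\to0$ in $L^1(\Q)$, and $v\to1/x$.
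\end{proposition}

\begin{proof}
Lemma~\ref{lem:ward} gives $v\ge1$. Lemma~\ref{lem:reg}(i), applied to each coordinate, gives $\E|X^1|^4\le Cd^2/\Pi(4k)^2$. So $v$ stays bounded and the $O_{ij}$ are bounded in $L^2$. It is therefore enough to prove the first two limits in probability.

\smallskip\noindent\emph{One replica.}
The law of $X^1$ is rotation invariant, and it is log-concave by Lemma~\ref{lem:resample}. Any such vector in $\R^d$ satisfies $\operatorname{Var}|X^1|\le(\E|X^1|)^2/d$, see \cite{Bob03}. Hence $O_{11}\to1$.

\smallskip\noindent\emph{A dichotomy.}
Let $S=[0,4k)$ and $I_j=[jk,jk+u)$ for $j=0,1,2,3$. Let $E_0$ be the event that $\gamma^1,\gamma^2$ have no contact in $S$, and $E_1$ the event that they have a contact in each $I_j$. We have $T_{12}\ge k$ on $E_0$ and $T_{12}<k$ on $E_1$. By \eqref{plateau},
\[
1-\Q(E_0\cup E_1)\le4\big(\Pi(u)-\Pi(4k)\big)\to0 .
\]

\noindent\emph{Replicas that are together.}
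On $E_1$, the distance $|\gamma^1_{jk}-\gamma^2_{jk}|$ is at most $\varrho$ plus the oscillations of the two paths on $I_j$. By Lemma~\ref{lem:reg}(ii),
\[
\E\big[|X^1-X^2|\ind_{E_1}\big]\le C\sqrt{\frac{du}{k\,\Pi(u)}}=o(\sqrt d).
\]
Thus $(O_{12}-1)\ind_{E_1}\to0$.

\smallskip\noindent\emph{Replicas that are apart.}
Let $\cC$ be the set of pairs $(\gamma,\eta)$ with no contact in $S$ and with $|X(\gamma)\cdot X(\eta)|>d^{1/4}|X(\gamma)|$. For $e=X^1/|X^1|$, the pair $(e,V_{S^c})$ is independent of $V'_S$. So Lemma~\ref{lem:reg}(i) applies in the environment $V^S$, and Chebyshev's inequality gives $\E\mu^S(\cC_\gamma)\le Cd^{-1/2}/\Pi(4k)$. Lemma~\ref{lem:resample}(ii) with $w=\frac14\log d$ then shows that $\Q((\gamma^1,\gamma^2)\in\cC)\to0$. Thus $O_{12}\ind_{E_0}\to0$.

\smallskip
Finally, Lemma~\ref{lem:ward} with $n=1$ gives $1/v=\E[O_{11}-O_{12}]\to x$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

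By compactness, it suffices to treat sequences along which $d,k_1\to\infty$ and $\Pi(k_l)\to x_l$ for each $l$. By Theorem~\ref{thm:slow}, replacing $k_l$ with $\min(k_l,\lfloor N/4\rfloor)$ changes the relations with vanishing probability. So we may assume that \eqref{seq} holds for each $k=k_l$.

\smallskip\noindent\emph{Meeting times.}
Each relation $\{T_{ij}<k_l\}$ is transitive with probability tending to one. This is clear if $x_l=0$. If $x_l>0$, Proposition~\ref{prop:overlap} shows that $|X^i-X^j|/\sqrt{dv}$ is close to $0$ for related indices and close to $\sqrt2$ for the others. Transitivity then follows from the triangle inequality.

Let $A$ be an event determined by $(T_{ij})_{i,j\le n}$, and let $i\le n$. Lemma~\ref{lem:ward} reads
\[
n\,\E[\ind_AO_{i,n+1}]=\sum_{j\le n}\E[\ind_AO_{ij}]-\frac1v\,\Q(A).
\]
If $x_l>0$, Proposition~\ref{prop:overlap} turns this into
\[
\Q\big(A,\ T_{i,n+1}<k_l\big)=\E\Big[\ind_A\,\frac{\#\{j\le n:T_{ij}<k_l\}-x_l}n\Big]+o(1).
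\]
If $x_l=0$ the same formula holds, because both sides are $\Q(A)+o(1)$. This is the rule \eqref{rule}. The partitions are nested, so the probabilities of joining each block at each level determine the law of their extension to $n+1$. Induction on $n$ proves the first assertion.

\smallskip\noindent\emph{Distances.}
Assume \eqref{seq} and $N/k\to\infty$, and let $Y=\gamma^1-\gamma^2$. We show that $\{T_{12}<k\}$ and $\{|Y_0|\le\sqrt{dk}\}$ differ by an event of vanishing probability.

First consider $\{T_{12}\ge k,\ |Y_0|\le\sqrt{dk}\}$. We may assume $x>0$. Take $T=\lceil4/c_1^2\rceil k$, $S=[1-T,T]$, $r=c_1\sqrt{dT}\ge2\sqrt{dk}$ and $\cG=\{0\}$. By Theorem~\ref{thm:slow}, $\Pi(2T)\to x$. So it is enough to bound the probability of the set $\cC$ of pairs that have no contact in $S$ and are within distance $r/2$ at time $0$.

Suppose that $\cS_d(V)\cap\cS_d(V^S)=\emptyset$. We claim that $\mu\otimes\mu^S(\cC)\le2e^{-d}$. Pairs $(\gamma,\eta)\in\cC$ with $\gamma_0\notin\cS_d(V^S)$ contribute at most $e^{-d}$, by integrating over $\eta$ first. For the other pairs $\gamma_0\notin\cS_d(V)$. Then the ball of radius $r/2$ around $\eta_0$ has $\mu$-mass at most $e^{-d}$ at time $0$, and we integrate over $\gamma$ first. This proves the claim. Lemma~\ref{lem:sep} now gives $\E\mu^S(\cC_\gamma)=O(1/d)$, and we conclude by Lemma~\ref{lem:resample}(ii) with $w=\frac12\log d$.

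For the other direction, use Lemma~\ref{lem:reg}(ii) and the bound $\E|Y_t-Y_0|^2\le2dt$ from Lemma~\ref{lem:ward}. For any $u\le k$ they give
\[
\Q\big(T_{12}<k,\ |Y_0|>\sqrt{dk}\big)\le\Pi(u)-\Pi(k)+C\min\Big(\sqrt{\frac u{k\,\Pi(u)}},\ \frac{u^2}k\Big).
\]
If $x>0$, take $u$ as in \eqref{plateau}. If $x=0$, fix $\delta>0$ and take $u=\lfloor k^{1/4}\rfloor$ if this gives $\Pi(u)\le\delta$. Otherwise take the largest $u$ with $\Pi(u)>\delta$. For this choice, Theorem~\ref{thm:slow} gives $\Pi(u)\to\delta$ and $u/k\to0$. Either way the bound is at most $\delta+o(1)$, and $\delta$ is arbitrary. \qed

\section{Convexity and regularity: proof of Lemmas~\ref{lem:resample} and~\ref{lem:reg}}\label{sec:lemmas}

\subsection{The environment seen from the polymer}

We first prove that, for every bounded Borel function $\phi$ on $\Omega$,
\begin{equation}\label{MK}
\E\Big[\frac1{\mu(e^{\phi(\cdot-\gamma)})}\Big]\le\exp\big(-\E\,\phi(\gamma^2-\gamma^1)\big).
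\end{equation}
The corresponding equality, for Dirichlet processes, is the identity of Cifarelli and Regazzini \cite{CR90}.

Let $G(s)$ be the left-hand side with $s\phi$ in place of $\phi$. Write it as an integral over $\gamma$. The factor $Z$ cancels, and for fixed $\gamma$ the fields $V_t(\gamma_t+\cdot)$ have the law of $V$. Therefore $G(s)=\int\E[1/\Xi(s,\gamma,V)]\,d\gamma$, where
\[
\Xi(s,\gamma,V)=\int_\Omega\exp\Big(s\phi(y)+\sum_t\big(V_t(y_t)-V_t(0)\big)-\q(\gamma,y)-\tfrac12\q(y,y)\Big)dy .
\]
The exponent is affine in $(s,\gamma,V)$. By H\"older's inequality, $1/\Xi$ is jointly log-concave.

Expand $V=\E V+\sum_jg_jh_j$, with $(h_j)$ an orthonormal basis of the Cameron--Martin space and $(g_j)$ i.i.d.\ standard Gaussians. Pr\'ekopa's theorem \cite{Pre73} states that marginals of log-concave functions are log-concave. Hence $\E[\int d\gamma/\Xi(s,\gamma,V)\mid(g_j)_{j>J}]$ is log-concave in $s$. By reverse martingale convergence it tends to $G(s)$ as $J\to\infty$, so $G$ is log-concave. Since $G(0)=1$ and $G'(0)=-\E\phi(\gamma^2-\gamma^1)$, this proves \eqref{MK}.

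The same argument, without the integral over $\gamma$, shows that the density $\E[1/\Xi(0,\gamma,V)]$ of $\gamma$ is log-concave.

\subsection{Proof of Lemma~\ref{lem:resample}}

We claim that, for all $s>0$,
\begin{equation}\label{harris}
\E\Big[\frac Z{Z+sZ^S(\cC_\gamma)}\Big]\le\E\Big[\frac1{1+s\mu(\cC_\gamma)}\Big].
\end{equation}
The left-hand side equals
\[
\int_\Omega d\gamma\int_0^\infty d\lambda\ \E\big[e^{H(\gamma)}e^{-\lambda Z}e^{-\lambda sZ^S(\cC_\gamma)}\big],
\]
and the right-hand side is the same expression with $Z(\cC_\gamma)$ in place of $Z^S(\cC_\gamma)$. Fix $\gamma$, $\lambda$ and $V_{S^c}$. Let $\tilde\E$ be the expectation over $V_S$ tilted by $e^{H(\gamma)}$. The tilt keeps the covariance and adds $\beta^2R(\cdot-\gamma_t)$ to the mean of $V_t$ for $t\in S$. This added mean vanishes along every path of $\cC_\gamma$. So $Z(\cC_\gamma)$ under $\tilde\E$ has the law of $Z^S(\cC_\gamma)$, and it remains to check that
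\[
\tilde\E[e^{-\lambda Z}]\ \tilde\E[e^{-\lambda sZ(\cC_\gamma)}]\le\tilde\E[e^{-\lambda Z}e^{-\lambda sZ(\cC_\gamma)}].
\]
Both functions are non-increasing in $V_S$. By Pitt's theorem \cite{Pit82}, such functions of a Gaussian vector with non-negative covariances are positively correlated. Apply it to step-function approximations of $V$, with the paths restricted to a bounded set, and pass to the limit by bounded convergence. This proves \eqref{harris}.

Suppose that $\cC$ depends only on the difference of the paths. Apply \eqref{MK} with $\phi$ equal to $\log(1+s)$ on the corresponding set of differences and to $0$ elsewhere. It bounds the right-hand side of \eqref{harris} by $(1+s)^{-p}$. Taking $s=e^w$, we get
\begin{equation}\label{gap}
\Q\big(Z^S(\cC_\gamma)\le e^{-w}Z\big)\le2e^{-wp}.
\end{equation}
Item (i) follows by choosing for $\cC$ all pairs with no contact in $S$, since $(F,F^S)$ is exchangeable. Item (iii) follows from \eqref{gap}, from (i), and from $p\le\Pi(|S|)$. For (ii), take $s=1$ in \eqref{harris}:
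\[
\frac p2\le\E\frac{\mu(\cC_\gamma)}{1+\mu(\cC_\gamma)}\le\E\frac{Z^S(\cC_\gamma)}{Z+Z^S(\cC_\gamma)}\le\Q(Z^S\ge e^wZ)+e^w\,\E\mu^S(\cC_\gamma).
\]
We conclude by (i). \qed

\subsection{Proof of Lemma~\ref{lem:reg}}

For any $U$, Markov's inequality gives $\mu(|U|>\log\mu(e^{|U|})+y)\le e^{-y}$. Hence $\|U\|_{L^w(\mu)}\le\log\mu(e^{|U|})+w$. Take $U=\lambda e\cdot X_b$ and use \eqref{shear} and \eqref{shearF}. The latter remains valid for the random direction $e$, by the independence assumption. We obtain
\[
\lambda\nn{e\cdot X_b}_w\le w+\log2+\tfrac12\lambda^2\|b\|^2+4\sigma(|S|).
\]
Optimizing in $\lambda$ proves (i).

For (ii), fix a coordinate vector $e$. Set $a(k)=\nn{e\cdot(\eta_k-\eta_0)}_w$ and $w_k=w+1/\Pi(k)$. We claim that
\begin{equation}\label{incr}
a(k)\le C\sqrt{kw_k}.
\end{equation}
For $k\le l\le N$ put $A_l=\sqrt{lw_k}\,(l/k)^{1/4}$. If $l>N/4$, then (i) with $S=\T$ and \eqref{sigma} give $a(l)\le CA_l$. If $l\le N/4$, use the tent $b_t=(l-|t-l|)_+$. It satisfies $\|b\|^2\le3l$ and
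\[
X_b(\eta)=2\eta_l-\eta_0-\eta_{2l}+\frac{l^2}N\,X_{\ind}(\eta),
\]
where $\ind$ is the constant profile, for which $\|\ind\|^2=1/N$. Apply (i) and \eqref{sigma} to $b$ and to $\ind$:
\[
\nn{e\cdot(2\eta_l-\eta_0-\eta_{2l})}_w\le CA_l+C(l/N)^{5/4}A_l\le CA_l .
\]
Thus $a(l)\le\frac12a(2l)+CA_l$. Iterating from $l=k$ proves \eqref{incr}, because $A_{2l}=2^{3/4}A_l$.

Minkowski's inequality gives $\nn{\,|U|\,}_w^2\le\sum_{a=1}^d\nn{U_a}_w^2$ for vector-valued $U$. So an increment of length $2^j\le k$ has norm at most $C\sqrt{d2^jw_k}$. Writing each $t\le k$ in binary and using \eqref{max}, we get
\[
\nn{\osc_k}_w\le C\sum_{2^j\le k}(k/2^j)^{1/4}\sqrt{d2^jw_k}\le C\sqrt{dkw_k}.
\]
This proves (ii). \qed

\section{Proof of Theorem~\ref{thm:long} and Corollary~\ref{cor}}\label{sec:long}

From now on, constants may depend on $d$, $R$, $\beta$ and the order of the moments. Set $\Lambda(p)=\tF_p-p\tf$ for $p\in(0,1]$ and $\Lambda(0)=0$. This function is convex and non-negative, and $\Lambda(1)=-\tf$.

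\subsection{Point-to-point partition functions}

Let $g$ be the standard Gaussian density and $Q=[-\frac12,\frac12]^d$. For $n\ge2$, with $x_0=x$ and $x_n=y$, define
\begin{align*}
K_{s,n}(x,y)&=\int\prod_{t=1}^ng(x_t-x_{t-1})\prod_{t=1}^{n-1}e^{V_{s+t}(x_t)}\,dx_1\cdots dx_{n-1},\\
W_{s,n}(x,y)&=K_{s,n}(x,y)\exp\Big(\int_QV_{s+n}(y+z)\,dz-\frac d{12}-n\tf\Big).
\end{align*}
The function $\log K_{s,n}(x,y)+\frac12(|x|^2+|y|^2)$ is convex. This has two consequences. First, in each variable, the values of $K$ on a unit cube are at most $C$ times the largest value at a corner. Second, restricting the position at time $s+n$ to $y+Q$ and applying Jensen's inequality gives
\begin{equation}\label{super}
W_{s,n+n'}(x,z)\ge W_{s,n}(x,y)\,W_{s+n,n'}(y,z).
\end{equation}
By shear invariance, $W_{s,n}(x,y)$ has the law of $e^{-|x-y|^2/2n}W_{0,n}(0,0)$, and likewise for $K$.

Let $m_n(p)=\E W_{0,n}(0,0)^p$. For $L\ge\sqrt d$, let $W^L_{s,n}(y)$ be $W_{s,n}(y,y)$ with all the $x_t$ restricted to $|x_t-y|\le L$. It increases to $W_{s,n}(y,y)$ as $L\to\infty$.

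\begin{lemma}\label{lem:compare}
For $p\in(0,1]$ and $n\ge2$,
\begin{equation}\label{mn}
c\,n^{-d/2}e^{n\Lambda(p)}\le m_n(p)\le Ce^{n\Lambda(p)} .
\end{equation}
Moreover, $\frac1N\log\E Z^p\to\tF_p$ and $\frac1N\E\log Z\to\tf$ as $N\to\infty$.
\end{lemma}

\begin{proof}
The upper bound follows from $K_{0,n}(0,0)\le\hat Z_{n-1}$. For the lower bound, split $\hat Z_{jn}$ according to the unit cubes visited at times $n,2n,\dots,jn$. Use $(\sum a_i)^p\le\sum a_i^p$, the bound by corners, and $\E(\int_Qe^{V_t})^p\le1$. This gives
\[
\E\hat Z_{jn}^p\le\Big(C\sum_{y\in\Z^d}e^{-p|y|^2/2n}\ \E K_{0,n}(0,0)^p\Big)^j .
\]
Letting $j\to\infty$ proves \eqref{mn}.

In $Z$, the paths with $|\eta_0|>N^2$ have mean weight at most $Ce^{-N^2}$. The paths with $\eta_0$ in a given unit cube have weight at most $C$ times a sum of $2^d$ translates of $\hat Z_N$. Hence $\limsup\frac1N\log\E Z^p\le\tF_p$.

Conversely, cut $\T$ into arcs of length $n$ and one arc of length between $n$ and $2n$. Keep only the paths that stay within distance $L$ of the origin. As in \eqref{super}, $Z$ is at least $e^{N\tf-L^2/2}$ times the product of the independent variables $W^L(0)$ of these arcs. So
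\[
\liminf_{N\to\infty}\frac1N\log\E Z^p\ge p\tf+\frac1n\log\E W_{0,n}^L(0)^p .
\]
Let $L\to\infty$ and then $n\to\infty$, using \eqref{mn}.

Finally, Gaussian concentration gives $0\le\frac1p\log\E Z^p-\E\log Z\le p\beta^2N/2$, and the same holds for $\hat Z_N$. Letting $p\to0$ proves the last assertion.
\end{proof}

\begin{lemma}\label{lem:strict}
If $\tf<0$, then $\Lambda(p)>0$ for every $p\in(0,1]$.
\end{lemma}

\begin{proof}
Suppose not. The zero set of $\Lambda$ is then an interval of positive length that contains $0$ but not $1$. So we can choose $0<q<q'<p\le1$ with
\[
\Lambda(q)=\Lambda(q')=0,\qquad\Lambda(p)>0,\qquad\frac qp\Big(1+\frac d2\Big)>\frac d2 .
\]
By \eqref{mn}, there are $n_0$ and $L$ such that $\E W^L_{0,n_0}(0)^p>1$. Let $a>0$ be the derivative at $p$ of $s\mapsto\log\E W^L_{0,n_0}(0)^s$. By Cram\'er's theorem, for large $j$ the event
\[
\prod_{i=0}^{j-1}W^L_{t+in_0,n_0}(y)\ge e^{aj}
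\]
has probability at least $e^{-paj}$. Thin it with an independent coin to obtain an event $B_{t,y}$ of probability exactly $e^{-paj}$.

Given a large $n$, take the least $j$ with $e^{paj}\ge n^{1+d/2}$, and set $h=jn_0=O(\log n)$. Let $\mathcal N$ count the events $B_{t,y}$ that occur, over $n/4\le t\le n/2$ and $y\in\Z^d$ with $|y|\le\sqrt n$. Then $c\le\E\mathcal N\le C$. Since $R$ has finite range, these events split into $O(\log n)$ families, each consisting of independent events. A Chernoff bound gives $\Q(\mathcal N>\log^3n)\le e^{-c\log^2n}$.

Write $W=W_{0,n}(0,0)$. On $B_{t,y}$, \eqref{super} gives
\[
W\ge e^{aj}\,W_{0,t}(0,y)\,W_{t+h,n-t-h}(y,0).
\]
The two random factors and the event $B_{t,y}$ are independent. Summing over $(t,y)$,
\[
\E[W^q\mathcal N]\ge c\,n^{(1+d/2)q/p}\min_{n/4\le t\le n}m_t(q)^2 .
\]
On the other hand $m_n(q')\le C$ by \eqref{mn}, so H\"older's inequality gives
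\[
\E[W^q\mathcal N]\le m_n(q)\log^3n+Ce^{-c\log^2n}.
\]
Let $\alpha=\limsup_n(-\log m_n(q)/\log n)$. By \eqref{mn}, $0\le\alpha\le d/2$. The last two displays give $\alpha\le2\alpha-(1+d/2)q/p$. Hence $\alpha>d/2$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:long}}

\emph{Item (i).} Suppose that $\Pi_N(N)\ge x>0$ along a subsequence, and let $p=x/2$. By Jensen's inequality and Lemma~\ref{lem:resample}(i) with $S=\T$,
\[
\E e^{p(F-\E F)}\le\E e^{p(F-F^{\T})}\le3
\]
along this subsequence. Lemma~\ref{lem:compare} then gives $\Lambda(p)=0$, which contradicts Lemma~\ref{lem:strict}.

\smallskip\noindent\emph{Item (ii).} Let $\tf_N(\beta)=\frac1N\E\log Z$ and $Y=\gamma^1-\gamma^2$. Gaussian integration by parts gives $\tf_N'(\beta)=-\beta\,\E R(Y_0)$. The convex functions $\tf_N(\beta)+\beta^2/2$ converge to $\beta^2/2$ on $[0,\beta_c]$. So at any $\beta>\beta_c$, the lower limit of their derivatives is at least $\beta_c$. That is,
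\[
\limsup_{N\to\infty}\E R(Y_0)\le1-\beta_c/\beta .
\]
Tile $\R^d$ by equal cubes $\Delta$, small enough that $R(x-y)\ge1/2$ for $x,y$ in the same cube. By the Cauchy--Schwarz inequality,
\[
\Q(|Y_0|<\varrho)\le C(d,R)\,\E\sum_\Delta\mu(\eta_0\in\Delta)^2\le2C(d,R)\,\E R(Y_0).
\]
We conclude with the union bound $1-\Pi_N(k)\le k\,\Q(|Y_0|<\varrho)$. \qed

\subsection{Proof of Corollary~\ref{cor}}

By Theorem~\ref{thm:long}(i), $\Pi(N_d)\to0$ if $N_d$ grows fast enough. For $y\in(0,x)$, let $k(y)$ be the first $k$ with $\Pi(k)<y$. For large $d$ we have $k_d<k(y)\le N_d$. Theorem~\ref{thm:slow}, applied to $k(y)-1$ and $k(y)$, gives $\Pi(k(y))\to y$. Since
\[
\{\Pi(T_{ij})\ge y\}=\{T_{ij}<k(y)\},
\]
Theorem~\ref{thm:main} shows that these events converge in law to $\{\tau_{ij}\le-\log y\}$, jointly over finitely many $i,j,y$. This is the claimed convergence.

For the last assertion, use Theorem~\ref{thm:long}(ii). If $\beta_d-\beta_c$ is small enough and $N_d$ is large enough, then $\Pi(d)\ge1-1/d$. So we can take $k_d=d$ and $x=1$. \qed

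\begin{thebibliography}{99}
\bibitem{BaS20} Y.~Bakhtin and D.~Seo. Localization of directed polymers in continuous space. \emph{Electron. J. Probab.} 25, 2020.
\bibitem{BC20} E.~Bates and S.~Chatterjee. The endpoint distribution of directed polymers. \emph{Ann. Probab.} 48, 2020.
\bibitem{BK24} G.~Ben Arous and P.~Kivimae. The free energy of the elastic manifold; and The Larkin mass and replica symmetry breaking in the elastic manifold. Preprints, 2024.
\bibitem{BN26} Q.~Berger and S.~Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707.
\bibitem{Bob03} S.~G. Bobkov. Spectral gap and concentration for some spherically symmetric probability measures. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1807, 2003.
\bibitem{BS98} E.~Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.} 197, 1998.
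\bibitem{BMP95} J.-P. Bouchaud, M.~M\'ezard and G.~Parisi. Scaling and intermittency in Burgers turbulence. \emph{Phys. Rev. E} 52, 1995.
\bibitem{CH02} P.~Carmona and Y.~Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124, 2002.
\bibitem{CGMMP98} C.~Castellano, A.~Gabrielli, M.~Marsili, M.~A. Mu\~noz and L.~Pietronero. High dimensional behavior of the Kardar--Parisi--Zhang growth dynamics. arXiv:cond-mat/9809197.
\bibitem{CR90} D.~M. Cifarelli and E.~Regazzini. Distribution functions of means of a Dirichlet process. \emph{Ann. Statist.} 18, 1990.
\bibitem{Com17} F.~Comets. \emph{Directed Polymers in Random Environments}. Lecture Notes in Math. 2175, Springer, 2017.
\bibitem{CN16} F.~Comets and V.-L. Nguyen. Localization in log-gamma polymers with boundaries. \emph{Probab. Theory Related Fields} 166, 2016.
\bibitem{CSY03} F.~Comets, T.~Shiga and N.~Yoshida. Directed polymers in a random environment: path localization and strong disorder. \emph{Bernoulli} 9, 2003.
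\bibitem{CV06} F.~Comets and V.~Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2, 2006.
\bibitem{CD90} J.~Cook and B.~Derrida. Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation. \emph{J. Phys. A} 23, 1990.
\bibitem{DZ22} S.~Das and W.~Zhu. Localization of the continuum directed random polymer. arXiv:2203.03607.
\bibitem{DS88} B.~Derrida and H.~Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51, 1988.
\bibitem{FH91} D.~S. Fisher and D.~A. Huse. Directed paths in a random potential. \emph{Phys. Rev. B} 43, 1991.
\bibitem{GG98} S.~Ghirlanda and F.~Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31, 1998.
\bibitem{HH85} D.~A. Huse and C.~L. Henley. Pinning and roughening of domain walls in Ising systems due to random impurities. \emph{Phys. Rev. Lett.} 54, 1985.
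\bibitem{Jag16} A.~Jagannath. On the overlap distribution of branching random walks. \emph{Electron. J. Probab.} 21, 2016.
\bibitem{Jun22} S.~Junk. Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase. arXiv:2202.02907.
\bibitem{JL26} S.~Junk and H.~Lacoin. The near-critical behavior for directed polymers in dimensions $d\ge3$. arXiv:2612.34815.
\bibitem{Mej04} O.~Mejane. Upper bound of a volume exponent for directed polymers in a random environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 40, 2004.
\bibitem{MP91} M.~M\'ezard and G.~Parisi. Replica field theory for random manifolds. \emph{J. Physique I} 1, 1991.
\bibitem{Pan13} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.
\bibitem{Pit82} L.~D. Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.} 10, 1982.
\bibitem{Pre73} A.~Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
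\bibitem{Rue87} D.~Ruelle. A mathematical reformulation of Derrida's REM and GREM. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{SVBO88} U.~Schulz, J.~Villain, E.~Br\'ezin and H.~Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51, 1988.
\end{thebibliography}

\end{document}
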